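\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hd}{\mathcal H_d}
\newcommand{\pd}{\mathfrak p_d}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\dd}{\mathsf d}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\title{Second-order asymptotics of best-packing\\ on spheres and curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the second term in the Tammes problem: the largest separation of $N$ points on the two-sphere equals $(8\pi/\sqrt3)^{1/2}N^{-1/2}$ minus a quantity of exact order $N^{-5/6}$. More generally, on a closed Riemannian manifold of dimension $2$, $8$ or $24$, the densest packing by balls of diameter $\delta$ falls short of the Euclidean density by a fraction comparable to $\delta^{2/3}$ times the mean of $|\Rm|^{1/3}$. The main tool is a rigidity estimate for crystals with arbitrary defects, valid for every lattice. It also gives a stability theorem with sharp length scale for the triangular, $E_8$ and Leech packings.
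\end{abstract}

{\let\thefootnote\relax
\footnotetext{{\it Mathematics Subject Classification.} Primary, 52C17; Secondary, 31C20, 52C25.}
\footnotetext{{\it Key words and phrases.} Tammes problem, best-packing, separation distance, Riesz energy, geometric rigidity.}}

\section{Introduction and main results}

A point set that is to discretize a $d$-dimensional manifold $A$ should be well separated, and such sets are commonly produced by minimizing a repulsive energy \cite{BHS}. Hardin, Saff and Vlasiuk \cite{HSV} showed that it is enough to let each point of a configuration $\omega_N$ interact with the set $\mathcal N_k(x;\omega_N)$ of its $k$ nearest neighbors. For the energy
\[
E^k_s(\omega_N)=\sum_{x\in\omega_N}\ \sum_{y\in\mathcal N_k(x;\omega_N)}|x-y|^{-s}
\]
they found the leading term of the minimum, and proved that minimizers have separation of order $N^{-1/d}$. As $s\to\infty$, each of these problems turns into \emph{best-packing}: find the largest separation $\delta_N(A)$ of $N$ points in $A$. For $A=\mathbb S^2$ this is the problem of Tammes.

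The leading term of $\delta_N(A)$ depends only on the volume of $A$. Curvature enters at the next order, and there the known bounds are far apart even on $\mathbb S^2$. The upper bounds of Fejes T\'oth \cite{FT43} and Robinson \cite{Rob} differ from the leading term $(8\pi/\sqrt3)^{1/2}N^{-1/2}$ by $O(N^{-3/2})$; in effect they charge for a bounded number of defects. The construction of Habicht and van der Waerden \cite{HW} loses $O(N^{-2/3})$, and its refinement by van der Waerden \cite{vdW} loses $O(N^{-5/6})$; see \cite{FT72}, and \cite{HZ} for constructions in higher dimensions. We prove that the last exponent is the true one, and we obtain the corresponding result on every closed manifold of dimension $2$, $8$ or $24$.

The paper is organized as follows. Subsections \ref{ss:prelim}--\ref{ss:notation} contain the statements and the notation. Section~\ref{s:geom} describes the strategy and proves the rigidity estimate. Section~\ref{s:proofs} applies it to packings. Section~\ref{s:conn} returns to Riesz energies and records what is left open.

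Our construction of good packings is essentially van der Waerden's; what is new is that nothing does better. We know of no earlier bound for the size of a code on $\mathbb S^2$ that falls below the leading term by an unbounded amount. In dimensions $8$ and $24$ we use the functions of Viazovska \cite{Via} and of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}, from which B\"or\"oczky, Radchenko and Ramos \cite{BRR} derived an earlier stability theorem. The closest relatives of our rigidity estimate are those of Friesecke, James and M\"uller \cite{FJM} for deformations, of M\"uller, Scardia and Zeppieri \cite{MSZ} and Lauteri and Luckhaus \cite{LL} for fields with dislocations, and the Korn--Poincar\'e inequality of Chambolle, Conti and Francfort \cite{CCF} for cracks. These control the rotation, or presuppose a global displacement. We must control the positions of the lattice sites, and no global displacement is given.

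\subsection{Preliminaries}\label{ss:prelim}

Throughout, $A$ is a smooth closed connected Riemannian manifold of dimension $d\ge2$, with volume $\Hd$ and curvature tensor $\Rm$. A set is \emph{$\delta$-separated} if its points are at mutual distances at least $\delta$. Let $P(A,\delta)$ be the largest cardinality of a $\delta$-separated subset of $A$, and let $\pd$ be the largest number of points per unit volume of a $1$-separated subset of $\R^d$. Then
\[
\mathfrak p_2=2/\sqrt3,\qquad \mathfrak p_8=16,\qquad \mathfrak p_{24}=2^{24}.
\]
These values are attained by the triangular, $E_8$ and Leech lattices with minimal distance $1$. In statements restricted to $d\in\{2,8,24\}$, the letter $\Lambda$ denotes that lattice. Elsewhere it is any lattice of full rank in $\R^d$.

A \emph{copy} of $\Lambda$ is its image $L$ under an isometry, and $\vec L=L-L$ is the parallel lattice through the origin. Fix a basis of $\Lambda$, and a radius $\rho_0$ so large that every ball of radius $\rho_0$ contains points $t,t+v_1,\dots,t+v_d$ of any given copy $L$, with $(v_i)$ an isometric image of that basis. For locally finite $Y,Y'\subset\R^d$ put
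\[
h_{x,\rho}(Y,Y')=\min\Big\{1,\ \max\Big(\sup_{y\in Y\cap B(x,\rho)}\dist(y,Y'),\ \sup_{y\in Y'\cap B(x,\rho)}\dist(y,Y)\Big)\Big\}.
\]
This quantity increases with the ball, and
\begin{equation}\label{e:tri}
h_{x,\rho}(Y,Y'')\le h_{x,\rho+1}(Y,Y')+h_{x,\rho+1}(Y',Y'').
\end{equation}
We measure the distance from $Y$ to a crystal near one point, and on a large ball, by
\[
\beta_\rho(x;Y)=\min_L h_{x,\rho}(Y,L),\qquad G_\rho(x,r;Y)=\inf_L\ \avg_{y\in B(x,r)}h_{y,\rho}(Y,L)^2,
\]
where $L$ ranges over the copies of $\Lambda$.

\subsection{Asymptotics of best-packing}

\begin{theorem}\label{t:main}
Let $d\in\{2,8,24\}$. There are constants $c_d,C_d>0$ such that for every $A$ the deficit
\[
\mathcal D(A,\delta)=\pd\,\Hd(A)\,\delta^{-d}-P(A,\delta)
\]
satisfies
\[
c_d\int_A|\Rm|^{1/3}d\Hd\le\liminf_{\delta\to0}\frac{\mathcal D(A,\delta)}{\delta^{2/3-d}}\le\limsup_{\delta\to0}\frac{\mathcal D(A,\delta)}{\delta^{2/3-d}}\le C_d\int_A|\Rm|^{1/3}d\Hd .
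\]
The last inequality holds in every dimension $d\ge2$.
\end{theorem}

If $A$ is embedded in $\R^p$, the Euclidean and geodesic distances between points about $\delta$ apart agree up to a factor $1+O(\delta^2)$. The theorem and its corollary therefore hold for either distance.

\begin{corollary}\label{c:tammes}
There are constants $c,C>0$ such that for all large $N$
\[
cN^{-5/6}\le\Big(\frac{8\pi}{\sqrt3\,N}\Big)^{1/2}-\delta_N(\mathbb S^2)\le CN^{-5/6}.
\]
More generally, if $d\in\{2,8,24\}$ and $A$ is not flat, then $(\pd\Hd(A)/N)^{1/d}-\delta_N(A)\asymp N^{-5/(3d)}$, with constants depending on $A$.
\end{corollary}

\subsection{Rigidity and the size of crystalline grains}

The next result makes no assumption on the number or the nature of the defects of $Y$.

\begin{theorem}\label{t:rigid}
Let $\Lambda\subset\R^d$ be any lattice and $\rho\ge\rho_0$. There is $C=C(\Lambda,\rho)$ such that for every locally finite $Y\subset\R^d$, every $x$ and every $r\ge1$,
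\[
G_\rho(x,r;Y)\le\frac{C}{r^{d-1}}\int_{B(x,10r)}\beta_{\rho+6}(y;Y)\,dy .
\]
\end{theorem}

Thus, when strain is charged linearly, a grain boundary costs a fixed amount per unit area, however small its angle.

Let $A_\delta$ denote $A$ with all lengths divided by $\delta$. For $X\subset A_\delta$ and $p\in A_\delta$, let $Y_p\subset T_pA_\delta\cong\R^d$ be the part of $X$ within the injectivity radius of $p$, written in normal coordinates.

\begin{theorem}\label{t:grain}
Let $d\in\{2,8,24\}$ and $\rho\ge\rho_0$.
\begin{enumerate}
\item[(a)] If $Y\subset\R^d$ is periodic and $1$-separated, with $(1-\varepsilon)\pd$ points per unit volume, then for every $r\ge1$ the mean over $x$ of $G_\rho(x,r;Y)$ is at most $C(d,\rho)\,\varepsilon r$.
\item[(b)] If $\delta$ is small and $X\subset A_\delta$ is a $1$-separated set of maximal cardinality, then for $1\le r\le\delta^{-2/3}$ the mean over $p$ of $G_\rho(0,r;Y_p)$ is at most $C(A,\rho)\,\delta^{2/3}r$.
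\end{enumerate}
\end{theorem}

The bound in (a) is sharp; see Section~\ref{s:conn}. By (b), an optimal Tammes configuration looks like a single triangular crystal on most caps that contain $o(N^{2/3})$ points.

\subsection{Notational conventions}\label{ss:notation}

Balls are open, and $tB$ is the ball concentric with $B$ of $t$ times its radius. We write $\avg$ for a mean value and $Dg$ for the linear part of an isometry $g$. The \emph{reciprocal lattice} of a copy $L$ is
\[
L^*=\{\zeta:\ \zeta\cdot v\in2\pi\Z\text{ for all }v\in\vec L\}.
\]
Positive constants $c,C$ may change from line to line. They depend only on $\Lambda$ and on the fixed radii $\rho$, unless a subscript indicates otherwise. The notation $a\asymp b$ means $ca\le b\le Ca$. We fix a smooth radial $\varphi\ge0$ of integral $1$, supported in $B(0,1)$ and bounded below on $B(0,1/2)$.

\section{Geometry of lattice fields}\label{s:geom}

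\subsection{Proof strategy and a metric on copies}

The lower bound in Theorem~\ref{t:main} rests on three properties.
\begin{itemize}
\item[(i)] \underline{Stability}: the deficit of a packing controls the integral of $\beta_\rho$, to the first power (Proposition~\ref{p:stab}).
\item[(ii)] \underline{Rigidity}: if this integral is much smaller than $w^{d-1}$ on a ball of radius $10w$, then the concentric ball of radius $w$ carries a single crystal. Its orientation is defined to within $1/w$.
\item[(iii)] \underline{Holonomy}: a loop of $n$ such balls can turn the crystal by only about $n/w$, whereas parallel transport turns it by about $|\Rm|\,n^2w^2$. For $w\asymp|\Rm|^{-1/3}$ and a large fixed $n$, one of the balls must fail (Proposition~\ref{p:hol}).
\end{itemize}
The main work is (ii). The density waves of a rotated lattice and those of a reference lattice solve the same Helmholtz equation, so their difference carries a conserved current. We use these currents to extend a crystalline region, and then to improve the fit.

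For an isometry $g$ put $[g]_x=|gx-x|+\|Dg-I\|$. Then
\[
[g^{-1}]_x=[g]_x,\qquad[gg']_x\le[g]_x+[g']_x,\qquad[g]_x\le(1+|x-y|)[g]_y .
\]
Hence
\[
\dd_x(L,L')=\min\big\{1,\ \min\{[g]_x:\ gL=L'\}\big\}
\]
is a metric, for which the set of copies is compact. Fix $a_0\in(0,1/4)$ so small that a symmetry $g$ of a copy is a translation if $\|Dg-I\|<4a_0$, and is the identity if $[g]_x<4a_0$ for some $x$.

\begin{lemma}\label{l:copies}
Let $L,L'$ be copies of $\Lambda$.
\begin{enumerate}
\item[(a)] For $\rho\ge\rho_0$ we have $h_{x,\rho}(L,L')\asymp\dd_x(L,L')$.
\item[(b)] There is $\sigma_0>0$ with the following property. If $b$ is a ball of radius $w\ge1$ and $\avg_{y\in b}\dd_y(L,L')^2\le\sigma\le\sigma_0$, then $L'=gL$ for an isometry $g$ with
\[
|gy-y|+w\|Dg-I\|\le C\sqrt\sigma\qquad(y\in b).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound $h_{x,\rho}\le C\dd_x$ is immediate. Conversely, suppose $h=h_{x,\rho}(L,L')$ is small. The points $t,t+v_i$ of $L\cap B(x,\rho)$ are within $h$ of points $t',t'+v_i'$ of $L'$. Inner products of lattice vectors of bounded length take finitely many values, so $(v_i)$ and $(v_i')$ have the same Gram matrix. The isometry $g$ that matches these points maps $L$ into $L'$, hence onto it, and $[g]_x\le Ch$.

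(b) Choose $y_0\in b$ and $g$ with $gL=L'$ and $[g]_{y_0}\le\sqrt\sigma$. If $\dd_y(L,L')<a_0$, the isometry attaining this distance differs from $g$ by a translation in $\vec L'$. So for $\zeta$ in a bounded basis of $L'^*$, and for all $y$,
\[
|e^{i\zeta\cdot(gy-y)}-1|\le C\dd_y(L,L').
\]
The real part of the mean of $e^{i\zeta\cdot(gy-y)}$ over $b$ is therefore at least $1-C\sigma$. But the mean of $e^{ip\cdot y}$ over $b$ has modulus at most $1-c\min\{1,w^2|p|^2\}$. Thus $w|(Dg-I)^T\zeta|\le C\sqrt\sigma$, and the claim follows.
\end{proof}

A \emph{lattice field} is a measurable assignment $x\mapsto L(x)$ of a copy to each point of $\R^d$. For such a field and a ball $B$ of radius $r$, set
\[
e(x)=\int_{B(x,1)}\dd_x(L(x),L(y))\,dy,\qquad\eta(B)=r^{1-d}\int_{10B}e,
\]
\[
D(B,L)=\avg_{x\in B}\dd_x(L(x),L)^2,\qquad D(B)=\min_LD(B,L).
\]

\begin{theorem}\label{t:field}
For every lattice field and every ball $B$ of radius at least $1$, we have $D(B)\le C\eta(B)$.
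\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:rigid}, given Theorem~\ref{t:field}]
Tile $\R^d$ by cubes of diameter $1$. On the cube with center $z$, let $L(\cdot)$ be a copy attaining $\beta_{\rho+4}(z;Y)$. If $|x-y|<1$, then $h_{x,\rho+1}(Y,L(y))\le\beta_{\rho+6}(x;Y)$. By \eqref{e:tri} and Lemma~\ref{l:copies}(a),
\[
e(x)\le C\beta_{\rho+6}(x;Y),\qquad h_{x,\rho}(Y,L)\le\beta_{\rho+6}(x;Y)+C\dd_x(L(x),L)
\]
for every copy $L$. Now apply Theorem~\ref{t:field} and use $\beta^2\le\beta$.
\end{proof}

\subsection{Main geometric lemma: conserved currents}

Fix a basis $\xi_1,\dots,\xi_d$ of $\Lambda^*$, and let $\Xi$ be the set of sums of its nonempty subsets. Choose $a_1>0$ so small that, for every copy $L$,
\begin{equation}\label{e:gram}
\xi,\xi'\in\Xi,\quad\zeta,\zeta'\in L^*,\quad|\zeta-\xi|\le a_1,\quad|\zeta'-\xi'|\le a_1\quad\Longrightarrow\quad\zeta\cdot\zeta'=\xi\cdot\xi'.
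\end{equation}
In particular, at most one $\zeta\in L^*$ lies within $a_1$ of $\xi$, and then $|\zeta|=|\xi|$. For $\xi\in\Xi$ and $\zeta\in L^*$ put
\[
c_\zeta=(1-|\zeta-\xi|^2/a_1^2)_+,\qquad\theta_\zeta(x)=\zeta\cdot(x-t)-\xi\cdot x\quad(t\in L).
\]
Modulo $2\pi$, the phase $\theta_\zeta$ does not depend on $t$. Define
\[
q_\xi=1-\sum_\zeta c_\zeta\cos\theta_\zeta,\qquad
J_\xi=2q_\xi\,\xi+\sum_\zeta c_\zeta(1-\cos\theta_\zeta)(\zeta-\xi),\qquad
H_\xi=\sum_\zeta c_\zeta\sin\theta_\zeta\,(\zeta+\xi).
\]
Each sum has at most one nonzero term. Put also
\[
\alpha_\xi=\min\{a_1,\dist(\xi,L^*)\},\qquad m=\dd_x(L,\Lambda).
\]
If $m<a_0$, there is a unique isometry $g$ with $g\Lambda=L$ and $[g]_x<a_0$, and we set $u=gx-x$. Otherwise we set $u=0$. All these quantities are functions of $L$ and $x$, and $|u|\le m$.

\begin{lemma}\label{l:current}
Let $\xi\in\Xi$.
\begin{enumerate}
\item[(a)] For fixed $L$, the vector fields $J_\xi$ and $H_\xi$ are divergence free. For fixed $x$, the quantities $J_\xi,H_\xi,\alpha_\xi$ are Lipschitz functions of $L$ in the metric $\dd_x$, uniformly in $x$.
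\item[(b)] We have $0\le q_\xi\le Cm^2$ and $m^2\le C\sum_iq_{\xi_i}$. If $\xi=\xi'\pm\xi''$ with $\xi',\xi''\in\Xi$, then $q_\xi\le C(q_{\xi'}+q_{\xi''})$.
\item[(c)] We have $\alpha_\xi\le Cm$, \ $|J_\xi-2q_\xi\xi|\le\alpha_\xi q_\xi$, \ and \ $|H_\xi+2(\xi\cdot u)\xi|\le Cm^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\nabla\theta_\zeta=\zeta-\xi$,
\[
\operatorname{div}J_\xi=\sum_\zeta c_\zeta\sin\theta_\zeta\,(|\zeta|^2-|\xi|^2)=0,\qquad
\operatorname{div}H_\xi=\sum_\zeta c_\zeta\cos\theta_\zeta\,(|\zeta|^2-|\xi|^2)=0 .
\]
Replacing $L$ by $gL$ replaces $\zeta$ by $Dg\,\zeta$ and changes $\theta_\zeta(x)$ by $\zeta\cdot(g^{-1}x-x)$. The quantities in question are bounded, so this gives the Lipschitz estimates.

(b) Let
\[
\varrho_\xi=\min_{\zeta\in L^*}\big(|\zeta-\xi|+|e^{i\zeta\cdot(x-t)}-e^{i\xi\cdot x}|\big).
\]
Then $\varrho_{\xi'\pm\xi''}\le\varrho_{\xi'}+\varrho_{\xi''}$. Writing $1-c\cos\theta=(1-c)+c(1-\cos\theta)$, we see that $q_\xi\asymp\min\{1,\varrho_\xi\}^2$. This proves the last assertion. If $L=g\Lambda$, the choice $\zeta=Dg\,\xi$ gives $\varrho_\xi\le C[g]_x$, so $q_\xi\le Cm^2$.

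Now suppose $\tau=\sum_i\varrho_{\xi_i}$ is small. By \eqref{e:gram}, the minimizing vectors are $Q\xi_i$ for an orthogonal $Q$ with $\|Q-I\|\le C\tau$. Hence $L=Q\Lambda+t$. The phases show that $Q^T(x-t)-x$ is within $C\tau$ of $\Lambda$, and by changing $t\in L$ we make it within $C\tau$ of $0$. Thus $m\le C\tau$.

(c) The first bound is clear, and the second follows from $c(1-\cos\theta)\le1-c\cos\theta$. The third is trivial unless $m$ is small. In that case $\zeta=Dg\,\xi=\xi+O(m)$ and $c_\zeta=1+O(m^2)$. Also, modulo $2\pi$,
\[
\theta_\zeta=\xi\cdot(g^{-1}x-x)=-\xi\cdot u+O(m^2).\qedhere
\]
\end{proof}

From now on these quantities are evaluated at $(L(x),x)$ for a given lattice field. The conservation laws then hold up to an error controlled by $e$.

\begin{lemma}\label{l:glue}
If $V=J_\xi$ or $V=H_\xi$, then for every $\phi\in C^1_c(\R^d)$,
\[
\Big|\int V\cdot\nabla\phi\Big|\le C\int e\,(|\phi|+|\nabla\phi|).
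\]
For every ball $B$ of radius $R\ge1$,
\[
\int_B\big|\alpha_\xi-\avg_B\alpha_\xi\big|\le CR\int_Be .
\]
\end{lemma}

\begin{proof}
Write $V^L$ for the field associated with a fixed copy $L$. For each $y$,
\[
\int V^{L(y)}(x)\cdot\nabla_x\big(\phi(x)\varphi(x-y)\big)\,dx=0 .
\]
Integrating in $y$, we obtain
\[
\int V\cdot\nabla\phi=\iint\big(V^{L(x)}(x)-V^{L(y)}(x)\big)\cdot\nabla_x\big(\phi(x)\varphi(x-y)\big)\,dy\,dx,
\]
and Lemma~\ref{l:current}(a) gives the first claim. That lemma also gives
\[
|\alpha_\xi-\alpha_\xi*\varphi|+|\nabla(\alpha_\xi*\varphi)|\le Ce,
\]
so the second claim follows from the Poincar\'e inequality.
\end{proof}

\subsection{Proof of the rigidity estimate}

\begin{proof}[Proof of Theorem~\ref{t:field}]
We choose a large $M\ge10^d$, then a large $C_0\ge1$, and then a small $\eta_0$. Constants written $C$ do not depend on these, and constants written $C_M$ may depend on $M$. Since $D\le1$, it suffices to prove
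\begin{equation}\label{e:claim}
\eta(B)\le\eta_0\quad\Longrightarrow\quad D(B)\le C_0\,\eta(B).
\end{equation}

First let $B$ have radius $r\in[1,M]$. Join any two of its points by a chain of at most $C_M$ balls of radius $1/4$, with consecutive centers at most $1/2$ apart. The triangle inequality, averaged over the balls of the chain, gives
\[
\int_B\int_B\dd_y(L(y),L(z))\,dy\,dz\le C_M\int_{2B}e .
\]
Taking $L=L(z)$ for a suitable $z$ proves \eqref{e:claim}, provided $C_0\ge C_M$.

Now let $r>M$, and assume \eqref{e:claim} for all radii in $[1,r/2]$. Put $\eta=\eta(B)\le\eta_0$ and $\sigma=C_0\eta$. We may make $\sigma$ as small as we wish by the choice of $\eta_0$.

\smallskip
\emph{Step 1: a crystalline seed.} The mean of $\eta(B(x_0,10^{-d}r))$ over $x_0\in B$ is at most $\eta$. So some ball $B_0=B(x_0,10^{-d}r)$ with $x_0\in B$ has $D(B_0)\le\sigma$. After applying an isometry, we may assume that the optimal copy for $B_0$ is $\Lambda$. Thus $\avg_{B_0}m^2\le\sigma$.

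Let $\bar\alpha$ be the mean of $\alpha_\xi$ over $10B$. By Lemma~\ref{l:glue}, $\avg_{10B}|\alpha_\xi-\bar\alpha|\le C\eta$. Restricting to $B_0$ and using $\alpha_\xi\le Cm$, we get $\bar\alpha\le C\sqrt\sigma$. For $\phi\in C^1_c(10B)$ put $\|\phi\|=\sup(|\phi|/r+|\nabla\phi|)$. Lemmas \ref{l:glue} and \ref{l:current}(c) now give
\begin{align}
\Big|\int q_\xi\;\xi\cdot\nabla\phi\Big|&\le C\sqrt\sigma\int q_\xi|\nabla\phi|+C\|\phi\|\,\eta r^d,\label{e:T}\\
\Big|\int(\xi\cdot u)\;\xi\cdot\nabla\phi\Big|&\le C\|\phi\|\Big(\eta r^d+\int_{\operatorname{supp}\phi}m^2\Big).\label{e:T2}
\end{align}

\emph{Step 2: growth of the seed.} We claim that
\begin{equation}\label{e:growth}
\int_{6B}m^2\le C\sigma r^d .
\end{equation}
For any vector $z$ there is $j$ with $|\xi_j\cdot z|\ge c|z|$. For $i\ne j$, one of $\xi_i$ and $\xi_i+\xi_j$ then has inner product with $z$ of modulus at least $c|z|/2$. By Lemma~\ref{l:current}(b),
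\begin{equation}\label{e:coerc}
\sum_{\xi\in\Xi}q_\xi\,(\xi\cdot z)^2\ge c\,m^2|z|^2 .
\end{equation}
We use a multiplier of Morawetz type \cite{Mor}. Put $z=x-x_0$, $R=8r$, $\psi=(1-|z|^2/R^2)_+$, and $\phi=(\xi\cdot z)\psi^n$ with $n\ge2$. Then $\|\phi\|\le Cn$, and
\[
\xi\cdot\nabla\phi=|\xi|^2\psi^n-\frac{2n}{R^2}(\xi\cdot z)^2\psi^{n-1},\qquad
|\nabla\phi|\le C\Big(\psi^n+\frac n{R^2}|z|^2\psi^{n-1}\Big).
\]
Let $I=nR^{-2}\int m^2|z|^2\psi^{n-1}$ and $I'=\int m^2\psi^n$. Summing \eqref{e:T} over $\xi$ and using \eqref{e:coerc}, we obtain
\[
I\le CI'+C\sqrt\sigma\,(I+I')+Cn\eta r^d .
\]
Since $|z|\ge10^{-d}r$ outside $B_0$, we also have $I'\le C\sigma r^d+CI/n$. Fix $n$ large, depending only on $\Lambda$. For small $\sigma$ we conclude that $I+I'\le C\sigma r^d$. As $\psi\ge c$ on $6B$, this proves \eqref{e:growth}.

\smallskip
\emph{Step 3: the error does not concentrate.} Put $w=r/M$. From here on a bar denotes convolution with $\varphi_w=w^{-d}\varphi(\cdot/w)$. Apply \eqref{e:T} with $\phi=\varphi_w(x-\cdot)$ and use \eqref{e:growth}. On $5B$ this gives
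\[
r\,|\xi\cdot\nabla\bar q_\xi|\le C_M(\sigma^{3/2}+\eta)\le\sigma,
\]
by the choice of $C_0$ and $\eta_0$. So $\bar q_\xi$ changes by at most $C\sigma$ along any segment in $5B$ parallel to $\xi$.

Start with $\bar q_{\xi_1}(x)$, where $x\in3B$, and move along $\xi_1$. Then use $\bar q_{\xi_1}\le C(\bar q_{\xi_2}+\bar q_{\xi_1+\xi_2})$, and move each of the two terms along its own vector. Continue in the same way with $\xi_3,\dots,\xi_d$. For a small $c_1>0$ and all $t\in[0,c_1r]^d$, the result is
\[
\bar q_{\xi_1}(x)\le C\sum_{(\zeta_1,\dots,\zeta_d)}\bar q_{\zeta_d}\Big(x+\sum_jt_j\zeta_j\Big)+C\sigma .
\]
The sum runs over the sequences with $\zeta_1=\xi_1$ and $\zeta_{j+1}\in\{\xi_{j+1},\zeta_j+\xi_{j+1}\}$, and all the points lie in $4B$. Each sequence is a basis of $\Lambda^*$. Averaging over $t$ and using \eqref{e:growth}, we get $\bar q_{\xi_1}(x)\le C\sigma$.

The same holds for each $\xi_i$, so $\overline{m^2}\le C\sigma$ on $3B$. For the balls $b_x=B(x,2w)$, $x\in B$, this yields
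\begin{equation}\label{e:noconc}
D(b_x,\Lambda)\le C\sigma,
\end{equation}
with $C$ independent of $M$.

\smallskip
\emph{Step 4: small balls are better on average.} If $\eta(b_x)\le\eta_0$, the induction hypothesis gives $D(b_x)\le C_0\eta(b_x)$. If $\eta(b_x)>\eta_0$, then \eqref{e:noconc} gives $D(b_x)\le CC_0\eta\le CC_0\eta(b_x)$. The mean of $\eta(b_x)$ over $x\in B$ is at most $C\eta/M$. Hence
\begin{equation}\label{e:small}
\avg_{x\in B}D(b_x)\le CC_0\,\eta/M .
\end{equation}

\emph{Step 5: one copy fits all the small balls.} Apply \eqref{e:T2} with $\phi=\varphi_w(x-\cdot)$ and with its first derivatives. The matrices $\xi\xi^T$, $\xi\in\Xi$, span the symmetric matrices. So the symmetric part $S$ of $\nabla\bar u$ satisfies
\[
r|S|+r^2|\nabla S|\le C_M\sigma\quad\text{on }5B .
\]
Since $\partial_i\partial_j\bar u_k=\partial_iS_{jk}+\partial_jS_{ik}-\partial_kS_{ij}$, we also have $r^2|\nabla^2\bar u|\le C_M\sigma$. Let $x_*$ be the center of $B$, and let $\Omega$ be the skew part of $\nabla\bar u(x_*)$. From $|u|\le m$ we get $r\|\Omega\|\le C_M\sqrt\sigma$. The isometry $gy=x_*+\bar u(x_*)+e^\Omega(y-x_*)$ therefore satisfies
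\begin{equation}\label{e:korn}
|gy-y-\bar u(y)|\le C_M\sigma\qquad(y\in3B).
\end{equation}

Fix $x\in B$, and let $L_x$ attain $D(b_x)$. By \eqref{e:noconc}, the mean of $\dd_y(L_x,\Lambda)^2$ over $b_x$ is at most $C\sigma$. By Lemma~\ref{l:copies}(b), $L_x=g_x\Lambda$ with $[g_x]_y<a_0/2$ on $b_x$. We claim that
\begin{equation}\label{e:local}
|u(y)-(g_xy-y)|\le4\,\dd_y(L(y),L_x)\qquad(y\in b_x).
\end{equation}
This is trivial if the distance on the right is at least $a_0/2$. Otherwise let $g'$ attain it, with $g'L_x=L(y)$. Then $g'g_x$ is the isometry that defines $u(y)$, and the left side equals $|g'g_xy-g_xy|\le2[g']_y$.

Convolution with $\varphi_w$ preserves affine functions. So \eqref{e:korn} and \eqref{e:local} give
\[
|gy-g_xy|\le C\sqrt{D(b_x)}+C_M\sigma\qquad(y\in B(x,w)).
\]
Both maps are affine and $w\ge1$, so a bound of the same form holds for $[gg_x^{-1}]_y$ on $b_x$. Hence
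\[
D(b_x,g\Lambda)\le CD(b_x)+C_M\sigma^2 .
\]
Average over $x\in B$ and use \eqref{e:small}:
\[
D(B)\le D(B,g\Lambda)\le\frac CM\,C_0\eta+C_MC_0^2\eta^2 .
\]
This is at most $C_0\eta$ when $M\ge2C$ and $\eta_0$ is small. The induction is complete.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Until Subsection~\ref{ss:constr} we assume $d\in\{2,8,24\}$.

\subsection{Stability in Euclidean space}

A \emph{cutoff at scale} $W\ge1$ is a smooth real function $\chi$, supported in $B(0,W)$, with $|\nabla^j\chi|\le W^{-j}$ for $j=0,1,2$.

\begin{proposition}\label{p:stab}
For every $\rho$, every $1$-separated $Y\subset\R^d$ and every cutoff $\chi$ at scale $W$,
\[
c\int\chi(x)^2\beta_\rho(x;Y)\,dx\le\pd\int\chi^2-\sum_{y\in Y}\chi(y)^2+CW^{d-2}.
\]
\end{proposition}

We first extract a measure of the defects from the proofs of optimality.

\begin{lemma}\label{l:defect}
To each $1$-separated $Y\subset\R^d$ one can attach a positive measure $\cS$, with $\cS(B(x,1))\le C$ for all $x$, so that the following hold.
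\begin{enumerate}
\item[(a)] For every cutoff at scale $W$, \ $c\int\chi^2d\cS\le\pd\int\chi^2-\sum_Y\chi^2+CW^{d-2}$.
\item[(b)] If $y,y'\in Y$ are distinct and $|y-y'|\le1+c$, then $|y-y'|-1\le C\,\cS(\{y\})$.
\item[(c)] For all $R,\tau>0$ there is $R'$, independent of $Y$ and $x$, such that $\cS(B(x,R'))\le1/R'$ implies $\beta_R(x;Y)\le\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case $\cS$ will commute with translations. If (c) failed, there would be sets $Y_n$ with $\cS_n(B(0,n))\le1/n$ and $\beta_R(0;Y_n)>\tau$. A subsequence converges locally to a $1$-separated set, and the formulas below show that the measure attached to the limit vanishes. So for (c) it suffices to show that $\cS=0$ forces $Y$ to be a copy of $\Lambda$.

\smallskip
\emph{The case $d=2$.} We follow the classical argument with truncated cells \cite{FT72}. Let $T_y$ be the part of the Voronoi cell of $y$ inside $B(y,1/\sqrt3)$. Let $a(y)=|T_y|-\sqrt3/2$, and let $U$ be the complement of $\bigcup_yT_y$. Set
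\[
\cS=\sum_ya(y)\delta_y+\mathbf 1_U\,dx .
\]
Each $y_j\ne y$ with $|y_j-y|<2/\sqrt3$ cuts from the disc a cap of half-angle $\vartheta_j\le\pi/6$, where $\cos\vartheta_j=\sqrt3\,|y_j-y|/2$. The caps do not overlap, because an open disc of radius $1/\sqrt3$ cannot contain three points of $Y$. Hence $\sum\vartheta_j\le\pi$. With $\gamma(\vartheta)=1-\sin(2\vartheta)/(2\vartheta)$, a cap has area $\vartheta\gamma(\vartheta)/3$, so
\[
3a(y)=\gamma(\tfrac\pi6)\Big(\pi-\sum_j\vartheta_j\Big)+\sum_j\vartheta_j\big(\gamma(\tfrac\pi6)-\gamma(\vartheta_j)\big)
\ge c\Big(\pi-\sum_j\vartheta_j\Big)+c\sum_j\vartheta_j\big(\tfrac\pi6-\vartheta_j\big).
\]
This gives $a(y)\ge0$ and (b).

If $a=a(y)$ is small, then exactly six of the $\vartheta_j$ equal $\pi/6-O(a)$, and the others sum to $O(a)$. The six corresponding neighbors are within $Ca$ of the vertices of a regular hexagon of side $1$ centered at $y$. Thus $T_y$ lies in the $Ca$-neighborhood of a regular hexagon of area $\sqrt3/2\le|T_y|$ centered at $y$. It follows that $|\int_{T_y}(x-y)\,dx|\le Ca(y)$, a bound that is trivial when $a(y)$ is not small. By Taylor's formula,
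\[
\Big|\int_{T_y}\big(\chi(x)^2-\chi(y)^2\big)dx\Big|\le\frac{Ca(y)|\chi(y)|}{W}+\frac C{W^2}\le\frac12a(y)\chi(y)^2+\frac C{W^2}.
\]
Summing over the $O(W^2)$ relevant points gives (a). If $\cS=0$, then $Y$ is nonempty and each of its points is surrounded by a regular unit hexagon of points of $Y$. So $Y$ is a copy of $\Lambda$.

\smallskip
\emph{The cases $d=8,24$.} Rescale so that $\Lambda$ is unimodular. The separation becomes $r_0=\sqrt2$ or $2$, and $\pd$ becomes $1$. By \cite{Via,CKMRV}, there is a radial Schwartz function $f$ with the following properties:
\begin{itemize}
\item $f(0)=\hat f(0)=1$, and $\hat f\ge0$;
\item $f(x)\le0$ for $|x|\ge r_0$, and in this region $f(x)=0$ only if $|x|^2\in2\Z$.
\end{itemize}
Poisson summation gives $\sum_\Lambda f(tv)=t^{-d}\sum_\Lambda\hat f(v/t)$. At $t=1$ it shows that $f$ and $\hat f$ vanish on $\Lambda\setminus\{0\}$. By the sign conditions these zeros are at least double, except possibly that of $f$ at radius $r_0$. Differentiating at $t=1$ then shows that $f'(r_0)<0$.

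Choose a nonzero Schwartz function $f_0\ge0$ such that $\hat f_0$ is supported in $B(0,1)$ and $|\hat f_0|^2\le\hat f$. Put $\mu=\sum_Y\delta_y$, $\nu=\mu-dx$, and
\[
\cS=\sum_y\Big(\sum_{y'\ne y}|f(y-y')|\Big)\delta_y+|f_0*\nu|^2dx .
\]
Then (b) follows from $f'(r_0)<0$.

We have $|f*\chi-\chi|\le CW^{-2}$ and $2\chi(y)\chi(y')=\chi(y)^2+\chi(y')^2-(\chi(y)-\chi(y'))^2$. Expanding the quadratic form, we obtain
\[
\langle\chi\nu,f*(\chi\nu)\rangle=\int\chi^2-\sum_y\chi(y)^2-\sum_y\chi(y)^2\sum_{y'\ne y}|f(y-y')|+O(W^{d-2}).
\]
The left side is at least $\|f_0*(\chi\nu)\|_2^2$. Since $|f_0*(\chi\nu)-\chi\,(f_0*\nu)|\le C/W$, it is at least $\frac12\int\chi^2|f_0*\nu|^2-CW^{d-2}$. This proves (a).

Finally, let $\cS=0$. We argue as in \cite[Section 8]{CE}. Since $f_0*\mu\equiv\int f_0$, the set $Y$ has one point per unit volume, and we may assume $0\in Y$. All squared distances in $Y$ are even integers, so $Y$ generates an even integral lattice $L$ of full rank. Its covolume is at least $1$, and $Y\subset L$, so $L$ is unimodular. Poisson summation gives $f_0*\sum_L\delta_v\equiv\int f_0$. As $f_0\ge0$, this forces $Y=L$. An even unimodular lattice with minimal distance at least $r_0$ in these dimensions is isometric to $\Lambda$ \cite{CS}.
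\end{proof}

An \emph{infinitesimal rigid motion} is an affine map whose linear part is skew.

\begin{lemma}\label{l:inf}
For every $\rho$ there is $R\ge\rho$ with the following property. For every copy $L$, every $x$ and every $u:L\cap B(x,R)\to\R^d$, there is an infinitesimal rigid motion $a$ with
\[
\max_{L\cap B(x,\rho)}|u-a|\le C\max\big\{|(v-v')\cdot(u(v)-u(v'))|:\ v,v'\in L\cap B(x,R),\ |v-v'|=1\big\}.
\]
\end{lemma}

\begin{proof}
We use three standard facts about the minimal vectors of $\Lambda$ \cite{CS}. They generate $\Lambda$. The matrices $vv^T$ span the symmetric matrices. For each minimal $v$, the minimal vectors at angle $\pi/3$ to $v$ span $\R^d$.

Write $\partial_vu=u(\cdot+v)-u$. Suppose $u:\Lambda\to\R^d$ satisfies $v\cdot\partial_vu=0$ for all minimal $v$. We show that $u$ is an infinitesimal rigid motion.

Let $v,v'$ be minimal vectors at angle $\pi/3$. On each coset of $\Z v+\Z v'$, the projection of $u$ to the plane of $v,v'$ preserves all edges of a triangular lattice to first order. It is therefore affine. These planes span $\R^d$ as $v'$ varies, so $\partial_v^2u=0$ for every minimal $v$. On such a coset, the equations $\partial_v^2u=\partial_{v'}^2u=\partial_{v-v'}^2u=0$ imply that $u$ is affine, so $\partial_{v'}\partial_vu=0$.

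Hence there is $n\ge1$ such that every $\partial_vu$ is periodic under $n\Lambda$. The function $n\partial_vu=u(\cdot+nv)-u$ is then invariant under every minimal vector, and so it is constant. Thus $u$ is affine. Its linear part is skew by the second fact.

The space of all maps $\Lambda\to\R^d$ is the algebraic dual of the space of finitely supported ones. So every finitely supported linear functional that vanishes on infinitesimal rigid motions is a finite combination of the functionals $u\mapsto v\cdot\partial_vu(z)$. Apply this to a basis of such functionals supported in a fixed large ball. The lemma follows after moving a point of $L$ near $x$ to the origin.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:stab}]
We may assume $\rho\ge\rho_0+4$. Take $R$ from Lemma~\ref{l:inf} for the radius $\rho+1$.

Suppose that $t=\beta_R(x;Y)$ is small, and let $L$ attain it. Each $v\in L\cap B(x,R)$ has a unique point $v+u(v)\in Y$ with $|u(v)|\le t$. If $|v-v'|=1$, then
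\[
|v+u(v)-v'-u(v')|-1=(v-v')\cdot(u(v)-u(v'))+O(t^2),
\]
and the left side is controlled by Lemma~\ref{l:defect}(b). The infinitesimal motion given by Lemma~\ref{l:inf} has size $O(t)$, so it is within $O(t^2)$ of the displacement of an isometry. Therefore
\begin{equation}\label{e:quad}
\beta_\rho(x;Y)\le C\,\cS(B(x,R+1))+Ct^2 .
\end{equation}

We also have
\begin{equation}\label{e:chain}
\beta_R(x;Y)\le C\int_{B(x,R+3)}\beta_\rho(y;Y)\,dy .
\end{equation}
Indeed, take the centers $z$ of those cubes of a grid of diameter $1$ that meet $B(x,R)$. Each has $\beta_{\rho-1}(z;Y)\le C\int_{B(z,1)}\beta_\rho$. The optimal copies at adjacent centers are close, by \eqref{e:tri} and Lemma~\ref{l:copies}(a), and chaining them gives \eqref{e:chain}.

Fix a small $\tau$, and take $R'\ge R+1$ from Lemma~\ref{l:defect}(c). Then for every $x$,
\[
\beta_\rho(x;Y)\le C_\tau\,\cS(B(x,R'))+C\tau\int_{B(x,R+3)}\beta_\rho(y;Y)\,dy .
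\]
This is trivial when $\cS(B(x,R'))>1/R'$, and otherwise it follows from \eqref{e:quad} and \eqref{e:chain}. Multiply by $\chi(x)^2$ and integrate, using $\chi(x)^2\le2\chi(y)^2+2|x-y|^2W^{-2}$. For a sufficiently small fixed $\tau$ the last term is absorbed, and
\[
\int\chi^2\beta_\rho\le C\int\chi^2d\cS+CW^{d-2}.
\]
Lemma~\ref{l:defect}(a) completes the proof.
\end{proof}

\subsection{Stability on a manifold}

We use the following standard estimates in $A_\delta$; see \cite[Section 6]{BK}. Suppose $\delta R$ is small in terms of $A$, and $|\Rm|\le k$ on $B(p,10R)$.
\begin{enumerate}
\item[(G1)] On $B(0,2R)$, the map $\exp_p$ changes distances and volumes by factors $1+O(kR^2)$.
\item[(G2)] Let $p'\in B(p,R)$, and let $\Pi$ be parallel transport along the segment from $p$ to $p'$. On $B(0,R)$, the map $\exp_{p'}^{-1}\circ\exp_p$ is within $O(kR^3)$ of the isometry $z\mapsto\Pi(z-\exp_p^{-1}p')$.
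\item[(G3)] If $\Rm(x)\ne0$, there are orthonormal vectors $e_1,e_2$ such that parallel transport $\Pi$ around the geodesic triangle $x,\ \exp_xte_1,\ \exp_xte_2$ satisfies $\|\Pi-I\|\asymp t^2|\Rm(x)|$. This holds when $\delta t$ is small, uniformly on compact subsets of $A$ where $\Rm\ne0$.
\end{enumerate}
The implied constants depend only on $d$. We always have $k\le C_A\delta^2$.

For $X\subset A_\delta$ define $\beta^A_\rho(p)=\beta_\rho(0;Y_p)$. On a ball of bounded radius, a map that distorts distances by a factor $1+O(t)$ is within $O(t)$ of an isometry. So (G1) gives, for $|z|\le R$ and $R\ge\rho+3$,
\begin{equation}\label{e:transfer}
\beta_\rho(z;Y_p)\le\beta^A_{\rho+1}(\exp_pz)+CkR^2,\qquad
\beta^A_\rho(\exp_pz)\le\beta_{\rho+1}(z;Y_p)+CkR^2 .
\end{equation}

\begin{proposition}\label{p:man}
If $\delta$ is small and $X\subset A_\delta$ is $1$-separated, then
\[
c\int_{A_\delta}\beta^A_\rho\le\pd\Hd(A_\delta)-\#X+C_A\,\delta\,\Hd(A_\delta).
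\]
\end{proposition}

\begin{proof}
Let $W=\delta^{-1/2}$. By (G1), there is $\lambda=1+O_A(\delta)$ such that every set $\lambda(Y_p\cap B(0,2W))$ is $1$-separated. Apply Proposition~\ref{p:stab} to this set, with radius $\rho+1$ and a fixed nonzero radial cutoff $\chi(z)=\chi_0(|z|/W)$. The dilation changes the second inequality of \eqref{e:transfer} only by $O_A(\delta)$.

Now integrate over $p\in A_\delta$ and divide by $\int\chi^2\asymp W^d$. For every $x$, (G1) gives
\[
\int_{A_\delta}\chi_0\big(\lambda\dist(p,x)/W\big)^2\,d\Hd(p)=(1+O_A(\delta))\int\chi^2 .
\]
Since $W^{-2}=\delta$ and $\#X\le C\Hd(A_\delta)$, all the errors are $O_A(\delta\,\Hd(A_\delta))$.
\end{proof}

\subsection{The cost of curvature}

In this subsection $\rho=\rho_0+2$.

\begin{proposition}\label{p:hol}
There are $\kappa>0$ and $n\in\mathbb N$, depending only on $d$, with the following property. Let $K\subset A$ be a compact set on which $\Rm\ne0$, and let $\delta$ be small in terms of $A$ and $K$. For $x\in K$, let $k(x)$ be the norm of the curvature of $A_\delta$ at $x$, and put $w(x)=(\kappa/k(x))^{1/3}$. Then for every finite $X\subset A_\delta$,
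\[
\int_{B(x,100nw(x))}\beta^A_{\rho+7}>\kappa\,w(x)^{d-1}.
\]
\end{proposition}

\begin{proof}
Write $k=k(x)$ and $w=w(x)$. As $\delta\to0$, we have $w\to\infty$ and $\delta w\to0$. So we may assume $|\Rm|\le2k$ on $B(x,1000nw)$.

Suppose the inequality fails. For $p\in B(x,3nw)$, (G1) and \eqref{e:transfer} give
\[
\int_{B(0,30w)}\beta_{\rho+6}(z;Y_p)\,dz\le C\kappa w^{d-1}+Ckw^{d+2}\le C\kappa w^{d-1},
\]
with $C$ independent of $n$. By Theorem~\ref{t:rigid}, there is a copy $L_p\subset T_pA_\delta$ with
\[
\avg_{z\in B(0,3w)}h_{z,\rho}(Y_p,L_p)^2\le C\kappa .
\]

Let $p,p'$ be two such points at distance at most $w$. Let $T$ be the isometry in (G2), with linear part $\Pi$. It agrees with the change of coordinates up to $O(kw^3)=O(\kappa)$. By \eqref{e:tri} and Lemma~\ref{l:copies}(a),
\[
\avg_{z\in B(0,w)}\dd_z(TL_p,L_{p'})^2\le C\kappa .
\]
We now fix $\kappa$ so small that Lemma~\ref{l:copies}(b) applies and yields
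\begin{equation}\label{e:step}
\vec L_{p'}=Q\,\Pi\,\vec L_p,\qquad Q\text{ orthogonal},\quad\|Q-I\|\le1/w .
\end{equation}

Take the triangle of (G3) with $t=nw$, and divide its sides into at most $4n$ segments of length at most $w$. Let $\Pi$ now denote its holonomy. Composing \eqref{e:step} around the triangle gives an orthogonal $Q$ with
\[
\|Q-I\|\le4n/w,\qquad Q\,\Pi\,\vec L_x=\vec L_x .
\]
Both $Q$ and $\Pi$ tend to $I$ as $\delta\to0$, so the lattice symmetry $Q\Pi$ is the identity. By (G3),
\[
\frac{c\kappa n^2}{w}=c\,k\,(nw)^2\le\|\Pi-I\|\le\frac{4n}w .
\]
This is false for $n>4/(c\kappa)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:main}]
Let $X\subset A_\delta$ be $1$-separated with $\#X=P(A,\delta)$, and let $K=\{|\Rm|\ge\tau\}\subset A$. Multiply the inequality of Proposition~\ref{p:hol} by $w(x)^{-d}$ and integrate over $K$ in $A_\delta$. On the balls involved, $w$ varies by a factor $1+o(1)$. Fubini's theorem therefore gives
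\[
\int_{A_\delta}\beta^A_{\rho+7}\ge c\int_K\frac1w=c\,\kappa^{-1/3}\,\delta^{2/3-d}\int_K|\Rm|^{1/3}d\Hd,
\]
where the last integral is taken in $A$. By Proposition~\ref{p:man}, the left side is at most $C\mathcal D(A,\delta)+C_A\delta^{1-d}$. Let $\delta\to0$ and then $\tau\to0$.
\end{proof}

\subsection{Construction and conclusion}\label{ss:constr}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:main}]
Here $d\ge2$ is arbitrary. Fix a continuous function $F>|\Rm|$ on $A$, and put $w=(\delta^2F)^{-1/3}$. In $A_\delta$, choose a maximal disjoint family of balls $B(p_j,w_j/5)$, where $w_j=w(p_j)$. For small $\delta$, the balls $B_j=B(p_j,w_j)$ cover $A_\delta$, and
\[
\sum_jw_j^{d-1}\le C\int_{A_\delta}\frac1w=C\delta^{2/3-d}\int_AF^{1/3}d\Hd .
\]
Let $Z$ be the $1$-neighborhood of $\bigcup_j\partial B_j$, so that $\Hd(Z)\le C\sum_jw_j^{d-1}$. The sets
\[
U_j=B_j\setminus\Big(Z\cup\bigcup_{i<j}B_i\Big)
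\]
partition $A_\delta\setminus Z$, and they are at mutual distances at least $1$.

By (G1), normal coordinates on $B_j$ distort distances and volumes by factors $1+O(1/w_j)$. In these coordinates take a periodic $1$-separated set with at least $\pd(1-1/w_j)$ points per unit volume, and dilate it by $1+C/w_j$. By averaging, some translate has at least $\pd(1-C/w_j)\Hd(U_j)$ points in $U_j$. The union of these pieces is $1$-separated in $A_\delta$. Hence $\mathcal D(A,\delta)\le C\sum_jw_j^{d-1}$. Finally, let $F$ decrease to $|\Rm|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:tammes}]
We have $P(A,\delta_N)\ge N>P(A,\delta)$ for every $\delta>\delta_N$. By Theorem~\ref{t:main},
\[
N=\pd\Hd(A)\,\delta_N^{-d}\big(1-t_N\delta_N^{2/3}\big),
\]
where $t_N$ lies between two positive constants for large $N$. Solving for $\delta_N$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:grain}]
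(a) Let $W\to\infty$ in Proposition~\ref{p:stab}. This shows that the mean of $\beta_{\rho+6}(\cdot\,;Y)$ is at most $C\varepsilon$. Now average Theorem~\ref{t:rigid} over $x$.

(b) By Proposition~\ref{p:man} and the upper bound in Theorem~\ref{t:main}, the mean of $\beta^A_{\rho+7}$ is at most $C_A\delta^{2/3}$. Theorem~\ref{t:rigid} and \eqref{e:transfer} then bound the mean of $G_\rho(0,r;Y_p)$ by $C_A(r\delta^{2/3}+r^3\delta^2)$. For $r\le\delta^{-2/3}$, the second term is at most the first.
\end{proof}

\section{Connections to Riesz energies and other packing problems}\label{s:conn}

\subsection{Nearest neighbor energies with large exponent}

Let $A\subset\R^p$ carry the Euclidean distance, and let $\mathcal E^k_s(A,N)$ be the minimum of $E^k_s$ over $N$-point configurations in $A$. The case $k=N-1$ is the full Riesz energy.

\begin{corollary}
Let $d\in\{2,8,24\}$, and suppose that $A$ is not flat. If $1\le k_N<N$ and $s_N/(N^{2/(3d)}\log N)\to\infty$, then
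\[
\Big(\frac{\pd\Hd(A)}N\Big)^{1/d}-\mathcal E^{k_N}_{s_N}(A,N)^{-1/s_N}\asymp N^{-5/(3d)},
\]
with constants depending on $A$.
\end{corollary}

\begin{proof}
The closest pair always contributes to $E^k_s$, and a best-packing configuration is a competitor. So $\delta_N^{-s}\le\mathcal E^k_s\le N^2\delta_N^{-s}$. Now apply Corollary~\ref{c:tammes}.
\end{proof}

For fixed finite $s$ some small strains cost only quadratically, and we make no claim about the second term. The leading term of the full energy on surfaces follows from the recent proof of universal optimality of the triangular lattice \cite{OAI}. Steinerberger \cite{Ste} uses projected pieces of that lattice to construct configurations of small energy on $\mathbb S^2$.

\subsection{Sharpness and remaining questions}

Fix two copies of $\Lambda$ that are not translates of each other. Divide $\R^d$ into cubes of side $\ell$, and fill them with the two copies in a checkerboard pattern, repeated with period $2\ell$. Delete the points within $1/2$ of a face. The result is $1$-separated, with $\varepsilon\le C/\ell$.

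For $C\le r\le\ell/C$, a fraction at least $cr/\ell$ of the balls $B(x,r)$ contain balls of radius $r/4$ well inside cubes of both kinds. On such a ball $G_\rho\ge c$, by Lemma~\ref{l:copies}. So the bound $C\varepsilon r$ in Theorem~\ref{t:grain}(a) cannot be improved, and neither can the power of $r$ in Theorem~\ref{t:rigid}.

We have not shown that the limit in Theorem~\ref{t:main} exists, and our constants are not explicit. The lower bound uses the dimension only through Proposition~\ref{p:stab}, so it holds in any dimension where that proposition is valid for some lattice. This is not the case for $d=3$, where the densest packings include all stackings of triangular layers. That case remains open.

\begin{thebibliography}{99}\small
\bibitem{BHS} S. V. Borodachov, D. P. Hardin and E. B. Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.
\bibitem{BRR} K. J. B\"or\"oczky, D. Radchenko and J. P. G. Ramos, A quantitative stability result for the sphere packing problem in dimensions 8 and 24, \emph{J. Reine Angew. Math.} 808 (2024).
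\bibitem{BK} P. Buser and H. Karcher, \emph{Gromov's Almost Flat Manifolds}, Ast\'erisque 81, 1981.
\bibitem{CCF} A. Chambolle, S. Conti and G. Francfort, Korn--Poincar\'e inequalities for functions with a small jump set, \emph{Indiana Univ. Math. J.} 65 (2016), 1373--1399.
\bibitem{CE} H. Cohn and N. Elkies, New upper bounds on sphere packings I, \emph{Ann. of Math.} 157 (2003), 689--714.
\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, The sphere packing problem in dimension 24, \emph{Ann. of Math.} 185 (2017), 1017--1033.
\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.
\bibitem{FT43} L. Fejes T\'oth, \"Uber eine Absch\"atzung des k\"urzesten Abstandes zweier Punkte eines auf einer Kugelfl\"ache liegenden Punktsystems, \emph{Jber. Deutsch. Math.-Verein.} 53 (1943), 66--68.
\bibitem{FT72} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, 2nd ed., Springer, 1972.
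\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.
\bibitem{HW} W. Habicht and B. L. van der Waerden, Lagerung von Punkten auf der Kugel, \emph{Math. Ann.} 123 (1951), 223--234.
\bibitem{HZ} J. Hamkins and K. Zeger, Asymptotically dense spherical codes I, II, \emph{IEEE Trans. Inform. Theory} 43 (1997), 1774--1798.
\bibitem{HSV} D. P. Hardin, E. B. Saff and O. Vlasiuk, Asymptotics of $k$-nearest neighbor Riesz energies, arXiv:2201.00474.
\bibitem{LL} G. Lauteri and S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.
\bibitem{Mor} C. S. Morawetz, Time decay for the nonlinear Klein--Gordon equation, \emph{Proc. Roy. Soc. A} 306 (1968), 291--296.
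\bibitem{MSZ} S. M\"uller, L. Scardia and C. I. Zeppieri, Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity, \emph{Indiana Univ. Math. J.} 63 (2014), 1365--1396.
\bibitem{OAI} OpenAI, Universal optimality of the triangular lattice, preprint, 2026.
\bibitem{Rob} R. M. Robinson, Arrangement of 24 points on a sphere, \emph{Math. Ann.} 144 (1961), 17--48.
\bibitem{Ste} S. Steinerberger, A set of points on the sphere with small Riesz energy, arXiv:2607.08049.
\bibitem{Via} M. Viazovska, The sphere packing problem in dimension 8, \emph{Ann. of Math.} 185 (2017), 991--1015.
\bibitem{vdW} B. L. van der Waerden, Punkte auf der Kugel. Drei Zus\"atze, \emph{Math. Ann.} 125 (1952), 213--222.
\end{thebibliography}

\end{document}
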